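# Entire functions with the same escaping set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when two transcendental entire functions $f$ and $g$ with bounded sets of singular values have the same escaping set. This happens exactly when $g^m\circ f^a=g^{m+b}$ for some $m\ge0$ and $a,b\ge1$, and it happens as soon as one escaping set contains the other. Nothing is assumed about singular orbits or growth, and the Julia sets may be the whole plane.

More generally, an entire function which maps one such escaping set into another becomes a semiconjugacy between iterates after composition with an iterate. We also give a local version. The proofs rest on a finiteness theorem for conformal copies of a spiral.

*2020 Mathematics Subject Classification.* Primary 37F10; Secondary 30D05.

## 1. Introduction

Let $f$ be a transcendental entire function, with Julia set $J(f)$. Its *escaping set* is
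$$I(f)=\{z: f^n(z)\to\infty\text{ as }n\to\infty\}.$$
Eremenko [7] proved that $J(f)=\partial I(f)$; see [4] for a recent survey. Write $M(r,f)=\max_{|z|=r}|f(z)|$, and let $M^n(r,f)$ be the $n$th iterate of this function of $r$. For large $r$, the *fast escaping set* [3, 16] is
$$A(f)=\{z:\text{there is }\ell\text{ with }|f^{n+\ell}(z)|\ge M^n(r,f)\text{ for all }n\}.$$
Sixsmith [18] refined this further, by singling out the set $A'(f)$ of points of $A(f)$ for which $|f^{n+1}(z)|=M(|f^n(z)|,f)$ for all large $n$.

These sets are all defined in terms of $f$. We study the inverse problem: how much of $f$, and of its rates of escape, can be recovered from the set $I(f)$ alone?

Two polynomials have the same escaping set exactly when they have the same Julia set. Such pairs were studied by Baker and Eremenko [1] and Beardon [2], and classified by Schmidt and Steinmetz [17]. For rational maps, Levin [12] proved a finiteness theorem for local symmetries of Julia sets. Levin and Przytycki [13] showed that non-exceptional maps with the same measure of maximal entropy satisfy a functional equation. Local versions are given in [6, 10].

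For transcendental functions the Julia set is often the whole plane, and then carries no information. Sufficient conditions for equality of escaping sets are known for some commuting pairs [11], but we know of no earlier result in the converse direction. We solve the problem in the *Eremenko–Lyubich class* $\mathcal B$, which consists of the transcendental entire functions whose critical and finite asymptotic values form a bounded set.

**Theorem 1.** *If $f,g\in\mathcal B$, then the following are equivalent.*

*(a) $I(f)\subset I(g)$.*

*(b) $I(f)=I(g)$.*

*(c) There are integers $m\ge0$ and $a,b\ge1$ such that $g^m\circ f^a=g^{m+b}$.*

*If these conditions hold, then $J(f)=J(g)$ and $A(f)=A(g)$.*

Example 1 shows that we cannot always take $m=0$, and that $I(f)$ does not determine $A'(f)$. In Example 2 we make condition (c) explicit when $g$ is an exponential map. Theorem 1 contrasts with a theorem of Rempe [15], by which quasiconformally equivalent functions in $\mathcal B$ are quasiconformally conjugate on sets of points whose orbits stay near infinity.

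We deduce Theorem 1 from a more general result. A *logarithmic tract* of $f$ is a component $V$ of $\{z:|f(z)|>\rho\}$, for some $\rho>0$, such that $f:V\to\{w:|w|>\rho\}$ is a universal covering. Every function in $\mathcal B$ has one.

**Theorem 2.** *Suppose that $f$ has a logarithmic tract, that $g\in\mathcal B$, and that $h$ is a non-constant entire function with $h(I(f))\subset I(g)$. Then there are $m\ge0$ and $a,b\ge1$ such that $H=g^m\circ h$ satisfies*
$$H\circ f^a=g^b\circ H.$$

Bergweiler and Hinkkanen [3] introduced $A(f)$ in order to study how semiconjugacies act on Julia sets. Theorem 2 goes the other way, and produces a semiconjugacy from a relation between sets. The hypothesis $g\in\mathcal B$ cannot be omitted; see Example 3.

Our third result shows that the rigidity is already present in every small piece of the escaping set.

**Theorem 3.** *Suppose that $f$ has a logarithmic tract, that $g\in\mathcal B$, and that $U$ is a domain which meets $J(f)$. Let $\Sigma$ be the set of non-constant holomorphic maps $\sigma:U\to\mathbb C$ such that $\sigma(I(f)\cap U)\subset I(g)$. Then the following hold.*

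*(a) For each $\sigma\in\Sigma$ there are $z_0\in U$, $l,m\ge0$ and $a,b\ge1$ with these properties. The maps $f^l$ and $g^m\circ\sigma$ are univalent near $z_0$, the point $f^l(z_0)$ is a repelling fixed point of $f^a$, and the germ $\tau$ at this point defined by $\tau\circ f^l=g^m\circ\sigma$ satisfies $\tau\circ f^a=g^b\circ\tau$.*

*(b) The set $\Sigma$ is at most countable.*

Every entire function maps its escaping set into itself. So, taking $f=g$ in Theorems 2 and 3, we see that a function $g\in\mathcal B$ shares its escaping set with only countably many transcendental entire functions $h$, whether in $\mathcal B$ or not. Each of these satisfies an equation $g^m\circ h\circ g^a=g^{m+b}\circ h$.

We do not know whether (b) in Theorem 1 can be replaced by $A(f)=A(g)$, or by $J(f)=J(g)\ne\mathbb C$. Our method says nothing when neither function lies in $\mathcal B$.

The idea of magnifying at a repelling periodic point, and showing that only finitely many maps arise, is due to Levin [12]. His argument uses a closed set, so that limits of symmetries are again symmetries. The escaping set is not closed and may be dense, and we assume only an inclusion. We use instead the fact that a spiral meets all its small translates, whereas a tract in logarithmic coordinates is disjoint from its translates. This property of tracts was exploited in a different way in [14]. A different rigidity phenomenon for curves in the escaping set was found recently in [5].

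In Section 2 we prove the finiteness theorem, which concerns only $g$. In Section 3 we construct spirals from a logarithmic tract of $f$. Theorems 1, 2 and 3 are proved in Section 4, and Section 5 contains the examples.

## 2. A finiteness result

We write $B(\zeta,r)$ for the open disc with centre $\zeta$ and radius $r$. A *continuum* is a non-empty compact connected set. In this section a *germ* is a germ of a holomorphic function at $0$, and $\mu^n$ also denotes the map $\zeta\mapsto\mu^n\zeta$.

We say that a continuum $K\subset\mathbb C\setminus\{0\}$ *winds* if some continuous branch of the argument, defined on a neighbourhood of $K$, has oscillation greater than $2\pi$ on $K$. The image of such a continuum under a continuous map sufficiently close to the identity also winds.

A *spiral set* is a pair $(X,\mu)$, with $X\subset\mathbb C$ and $0<|\mu|<1$, which has the following properties.

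(S1) $\mu X\subset X$.

(S2) For each $r>0$ there are continua $K'\subset K\subset X$ such that $0\in K$, $K'$ winds, and $\operatorname{dist}(0,K')>r$.

(S3) There is a univalent germ $\gamma$, with $\gamma(0)\ne0$, which maps all points of $X$ near $0$ into $X$.

**Theorem 4.** *Suppose that $g\in\mathcal B$. Then there is $R>0$ such that the set*
$$Z=\{z:|g^n(z)|\ge e^R\text{ for all }n\ge0\}$$
*contains no critical point of $g$, and the following holds for every spiral set $(X,\mu)$.*

*Call a germ **admissible** if it is univalent and maps all points of $X$ near $0$ into $Z$. Call germs $\phi$ and $\phi^*$ **equivalent** if $g^m\circ\phi=g^{m'}\circ\phi^*$ for some $m,m'\ge0$. Then:*

*(a) each admissible germ $\phi$ satisfies $g^m\circ\phi=g^{m+b}\circ\phi\circ\mu^a$ for some $m\ge0$ and $a,b\ge1$;*

*(b) only finitely many equivalence classes contain an admissible germ.*

We begin with two facts from plane topology.

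**Lemma 2.1.** *If $K$ winds and $0<|\epsilon|<\operatorname{dist}(0,K)$, then $K\cap(K+\epsilon)\neq\emptyset$.*

*Proof.* After a rotation we may assume that $\epsilon>0$. Suppose that the sets are disjoint. Then $K$ has a connected open neighbourhood $N$ which is disjoint from $N+\epsilon$ and from $\overline{B(0,\epsilon)}$, and which carries the given branch of the argument.

There is a path in $N$ along which the argument changes by more than $2\pi$. It has a subpath $\alpha$ which lies in the closed upper or lower half-plane and has real endpoints $x<-\epsilon$ and $x'>\epsilon$. Since $x<x+\epsilon<x'<x'+\epsilon$, the paths $\alpha$ and $\alpha+\epsilon$ meet. This is a contradiction. ∎

**Lemma 2.2.** *Suppose that $K$ and $\epsilon$ are as in Lemma 2.1. Suppose that $h_j$ are holomorphic functions, defined on discs which exhaust $\mathbb C$, and that $h_j(\zeta)\to\zeta+\epsilon$ locally uniformly. Then $K\cap h_j(K)\ne\emptyset$ for large $j$.*

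*Proof.* We conjugate $h_j$ to the translation. Let $\chi_0\ge0$ be a smooth compactly supported function on $\mathbb R$ with $\sum_n\chi_0(t+n)=1$, and set $\chi(\zeta)=\chi_0(\operatorname{Re}(\zeta/\epsilon))$. Take a disc $D\supset K\cup(K+\epsilon)$, and take $N$ such that $\chi$ vanishes near $\overline D+n\epsilon$ for $|n|\ge N$.

For large $j$ the maps $h_j^n$, $|n|\le N+1$, are defined near $\overline D$, where the inverse branch close to $\zeta-\epsilon$ is used for $n<0$. Put
$$H_j(\zeta)=\frac{\sum_{|n|\le N}\chi(h_j^n(\zeta))\,(h_j^n(\zeta)-n\epsilon)}{\sum_{|n|\le N}\chi(h_j^n(\zeta))}.$$
Then $H_j$ tends to the identity in $C^1(\overline D)$. Hence, for large $j$, it is injective on $D$ and $H_j(K)$ winds. A shift of the summation index gives $H_j\circ h_j=H_j+\epsilon$ on $K$. By Lemma 2.1, $H_j(K)$ meets $H_j(h_j(K))$, and the result follows. ∎

Next we recall the logarithmic change of variable [8, Section 2]. Choose $Q>0$ such that $B(0,e^Q)$ contains $g(0)$ and the singular values of $g$, and set $\mathcal T=\{w:|g(e^w)|>e^Q\}$. The exponential is injective on each component of $\mathcal T$. There is a holomorphic map $G$ on $\mathcal T$, with $\exp\circ\, G=g\circ\exp$, which maps each component conformally onto $\{\operatorname{Re}w>Q\}$. Every branch of its inverse satisfies
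$$|(G^{-1})'(w)|\le\frac{4\pi}{\operatorname{Re}w-Q}.\tag{2.1}$$

Set $R=Q+16\pi$, so that $Z$ contains no critical point of $g$, and let $Y=\exp^{-1}(Z)$. Then $Y\subset\mathcal T$ and $G(Y)\subset Y$. For $w\in Y$ put
$$\varrho(w)=\tfrac12(\operatorname{Re}w-Q)\ge8\pi\quad\text{and}\quad B(w)=B(w,\varrho(w)).$$

**Lemma 2.3.** *Suppose that $E\subset Y$ is connected, and that $w\in Y$.*

*(a) $E\cap(E+2\pi i)=\emptyset$.*

*(b) At most one point of $E$ has an exponential whose orbit under $g$ is bounded.*

*(c) The branch of $G^{-m}$ which takes $G^m(w)$ to $w$ maps $B(G^m(w))$ univalently into $B(w,2^{3-m}\pi)$.*

*Proof.* Each set $G^n(E)$ lies in one component of $\mathcal T$. The case $n=0$ gives (a).

By (2.1), points $w_1,w_2\in E$ satisfy $|G^n(w_1)-G^n(w_2)|\ge4^n|w_1-w_2|$. Suppose that the orbits of $e^{w_1}$ and $e^{w_2}$ are bounded. Then they lie in a compact subset $P$ of $\{|g|>e^Q\}$. The set $P$ meets only finitely many components of this open set, each in a compact set, on which every branch of the logarithm is bounded. So $|G^n(w_1)-G^n(w_2)|$ is bounded, and $w_1=w_2$. This proves (b).

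On $B(G(w))$ we have $|(G^{-1})'|\le4\pi/\varrho(G(w))\le1/2$. So the relevant branch maps this disc into $B(w,4\pi)\subset B(w)$, and (c) follows by induction. ∎

Now fix a spiral set $(X,\mu)$. Fix also $K'\subset K$ as in (S2), with $r=2\pi/|\mu|$.

By an *embedding* we mean a univalent map $\phi$, defined on a disc $\Delta$ centred at $0$, such that $\phi(X\cap\Delta)\subset Y$. By a *chart at* $w\in Y$ we mean a univalent map $\theta:B(w)\to\mathbb C$ such that
$$\theta(w)=0,\qquad 1\le|\theta'(w)|\le1/|\mu|,\qquad \theta^{-1}(X)\subset Y.$$
By Koebe's theorem, the inverse of a chart at $w$ is an embedding on $B(0,\varrho(w)/4)$, and this disc contains $B(0,2\pi)$.

**Lemma 2.4.** *Suppose that $\phi$ is an embedding. Then for each large $m$ there are $n(m)\ge0$ and a chart $\theta$ at $G^m(\phi(0))$ such that $\theta^{-1}=G^m\circ\phi\circ\mu^{n(m)}$ near $0$. Moreover, $n(m)\to\infty$.*

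*Proof.* Let $w=G^m(\phi(0))$, and let $G^{-m}$ be the branch which takes $w$ to $\phi(0)$. By Lemma 2.3(c), the map $\phi^{-1}\circ G^{-m}$ is defined on $B(w)$ for large $m$, and its derivative at $w$ tends to $0$ as $m\to\infty$. Choose $n=n(m)$ so that $\theta=\mu^{-n}\circ\phi^{-1}\circ G^{-m}$ satisfies $1\le|\theta'(w)|\le1/|\mu|$.

If $\theta(w')\in X$, then $\phi^{-1}(G^{-m}(w'))\in X$, by (S1). Hence $G^{-m}(w')\in Y$, and so $w'\in Y$. ∎

**Lemma 2.5.** *The points at which there is a chart have uniformly bounded real parts. In particular, if $\phi$ is an embedding, then $e^{\phi(0)}$ has a bounded orbit under $g$.*

*Proof.* Suppose that $\theta_j$ is a chart at $w_j$, and that $\operatorname{Re}w_j\to\infty$. The maps $\phi_j=\theta_j^{-1}$ are univalent on discs which exhaust the plane. By Koebe's distortion theorem we may assume that $\phi_j(\zeta)-w_j\to c\zeta$ locally uniformly, where $|\mu|\le|c|\le1$.

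For large $j$ the continuum $(\phi_j(K')-w_j)/c$ winds, and its distance from $0$ exceeds $|2\pi i/c|$. By Lemma 2.1, $\phi_j(K')$ meets $\phi_j(K')+2\pi i$. This contradicts Lemma 2.3(a). The second statement now follows from Lemma 2.4. ∎

**Lemma 2.6.** *Suppose that $\phi_j$ and $\phi_j^*$ are embeddings defined on a fixed disc. Suppose that the maps $h_j=\phi_j^{-1}\circ\phi_j^*$ are defined on a fixed disc $\Delta$ centred at $0$, and tend uniformly to the identity there. Then $h_j$ is the identity for large $j$.*

*Proof.* We show first that $h_j(0)=0$ for large $j$. If not, we pass to a subsequence and choose $n_j\to\infty$ such that $\mu^{-n_j}h_j(0)\to\epsilon$, where $|\mu|\le|\epsilon|\le1$. Since $h_j'\to1$ uniformly near $0$, we have
$$\mu^{-n_j}h_j(\mu^{n_j}\zeta)\to\zeta+\epsilon$$
locally uniformly in $\mathbb C$. By Lemma 2.2, $h_j(\mu^{n_j}K')$ meets $\mu^{n_j}K'$ for large $j$. Therefore
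$$\phi_j(\mu^{n_j}K)\cup\phi_j^*(\mu^{n_j}K)$$
is a connected subset of $Y$, and it contains $\phi_j(0)$ and $\phi_j^*(0)$. These points are equal, by Lemmas 2.5 and 2.3(b). So $h_j(0)=0$, which is a contradiction.

Now suppose that $h_j$ differs from the identity along a subsequence. Take $\gamma$ from (S3). After composing it with a power of $\mu$, we may assume that $\gamma(0)\in\Delta$. By the identity theorem, there is $n_j\ge0$ such that $h_j$ does not fix $\mu^{n_j}\gamma(0)$.

Since $h_j(0)=0$, the maps $\mu^{-n_j}\circ h_j\circ\mu^{n_j}$ tend to the identity locally uniformly in $\Delta$. So the embeddings $\phi_j\circ\mu^{n_j}\circ\gamma$ and $\phi_j^*\circ\mu^{n_j}\circ\gamma$ satisfy the hypotheses of the lemma on suitable small discs. They take different values at $0$, contrary to the first part of the proof. ∎

*Proof of Theorem 4.* Consider the inverses of the charts at points $w$ with $0\le\operatorname{Im}w<2\pi$, restricted to $B(0,2\pi)$. By Lemma 2.5 and Koebe's theorem, every sequence of these maps has a subsequence which converges to a univalent map. If a convergent sequence $(\phi_j)$ had distinct terms, then Lemma 2.6 would fail for $\phi_j^*=\phi_{j+1}$. So there are only finitely many such maps. Since $Y$ is $2\pi i$-periodic, the set $\mathcal E$ of germs $\exp\circ\,\theta^{-1}$, where $\theta$ is any chart, is finite.

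Let $\phi$ be admissible. A branch of $\log\phi$ is an embedding on a small disc. Hence, by Lemma 2.4,
$$g^m\circ\phi\circ\mu^{n(m)}\in\mathcal E\quad\text{for large }m.\tag{2.2}$$
Some element of $\mathcal E$ occurs for infinitely many $m$, and $n(m)\to\infty$. This gives (a).

Composition on the right with $\mu$ permutes the equivalence classes. The elements of $\mathcal E$ are admissible, so by (a) their classes lie in finite cycles of this permutation. By (2.2), the class of every admissible germ lies in one of these cycles. This gives (b). ∎

## 3. Spirals in a logarithmic tract

Suppose that $f$ has a logarithmic tract $V$. After increasing $\rho$, we may assume that $0\notin V$. There is a conformal map $\beta$ from $\{\operatorname{Re}z>\log\rho\}$ onto a component of $\exp^{-1}(V)$ such that
$$f(e^{\beta(z)})=e^z.$$
The image of $\beta$ is disjoint from its translates by non-zero multiples of $2\pi i$. So, by Koebe's theorem, $|\beta'(z)|\le4\pi/(\operatorname{Re}z-\log\rho)$.

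Set $q=\log\rho+8\pi$. On the half-plane $\{\operatorname{Re}z\ge q\}$ we have $|\beta'|\le1/2$. The map $\exp\circ\,\beta$ is a homeomorphism from this half-plane onto a closed subset of $\mathbb C$. Hence
$$\operatorname{Re}\beta(z)\to+\infty\quad\text{as }z\to\infty,\ \operatorname{Re}z\ge q.\tag{3.1}$$
Choose $L>|q|$ so large that $\operatorname{Re}\beta>q$ on the closure of the domain
$$\Omega=\{z:\operatorname{Re}z>q,\ |z|>L\}.$$
For $j\in\mathbb Z$ put $\beta_j=\beta+2\pi ij$. By (3.1),
$$\inf\{|\beta_j(z)|:z\in\overline\Omega\}\to\infty\quad\text{as }|j|\to\infty.\tag{3.2}$$
So there is $k_0\ge1$ such that $\beta_j(\overline\Omega)\subset\Omega$ for $|j|\ge k_0$. These images are pairwise disjoint, and each of them meets the half-plane $\{\operatorname{Re}z>L\}\subset\Omega$. The length metric $d$ on $\overline\Omega$ is complete and satisfies $d(z,z')\le|z-z'|+2\pi L$. Each $\beta_j$ with $|j|\ge k_0$ contracts it by a factor of at least two.

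For $k\ge k_0$, a *$k$-word* is a finite sequence $v=(j_1,\dots,j_n)$ of integers, called *letters*, with all $|j_i|\ge k$. A *word* is a $k_0$-word. We write $|v|=n$ and $\beta_v=\beta_{j_1}\circ\dots\circ\beta_{j_n}$, so that
$$f^{|v|}\circ\exp\circ\,\beta_v=\exp\quad\text{on }\Omega.\tag{3.3}$$

A point $z$ has *address* $(j_1,j_2,\dots)$ if $z\in\beta_{(j_1,\dots,j_n)}(\overline\Omega)$ for all $n$. A point has at most one address. Let $\Lambda_k\subset\Omega$ be the set of points with an address in which all $|j_i|\ge k$. By (3.1), (3.2) and (3.3),
$$\text{if }z\text{ has an address with }|j_n|\to\infty,\text{ then }e^z\in I(f).\tag{3.4}$$

Let $v$ be a non-empty $k$-word. Then $\beta_v$ has a fixed point $p\in\Lambda_k$, which attracts all of $\Omega$. We call $\mu=\beta_v'(p)$ the *multiplier* of $v$. The Koenigs function $\kappa=\lim\mu^{-n}(\beta_v^n-p)$ is univalent on $\Omega$, and $\kappa\circ\beta_v=\mu\kappa$. Finally,
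$$S_v=\{\infty\}\cup\bigcap_{n\ge0}\beta_v^n(\overline\Omega)$$
is a nested intersection of continua in the sphere, and so is a continuum. It contains $p$ and $\infty$, its finite points lie in $\Lambda_k$, and $\beta_v(S_v)\subset S_v$.

**Lemma 3.1.** *If $z\in\Lambda_k$ and $z^*\in\Omega$, then there are non-empty $k$-words $v_n$ such that $\beta_{v_n}(z^*)\to z$.*

*Proof.* The points $e_l=\beta(\beta_l(z^*))$, $l\ge k$, satisfy $|e_{l+1}-e_l|\le\pi$ and $\operatorname{Re}e_l\to\infty$. So there is $C$ such that every point of $\overline\Omega$ lies within $C$ of a point $e_l+2\pi ij=\beta_{(j,l)}(z^*)$, with $|j|\ge k$ and $l\ge k$.

Write $z=\beta_{(j_1,\dots,j_n)}(z_n)$, and choose such a pair $(j,l)$ for $z_n$. Then $v_n=(j_1,\dots,j_n,j,l)$ satisfies $d(z,\beta_{v_n}(z^*))\le2^{-n}(C+2\pi L)$. ∎

The start of the next proof is a standard argument with homoclinic orbits; compare [9].

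**Lemma 3.2.** *For each $k\ge k_0$, some $k$-word has a non-real multiplier.*

*Proof.* Suppose that all these multipliers are real. Let $p$, $\mu$ and $\kappa$ belong to the one-letter word $(k)$, and put $\gamma_v=\kappa\circ\beta_v\circ\kappa^{-1}$ for each $k$-word $v$. The fixed point $\zeta_n$ of $\mu^n\gamma_v$ tends to $0$, and its multiplier $\mu^n\gamma_v'(\zeta_n)$ is real. Hence $\gamma_v'(0)$ is real.

Let $\gamma=\gamma_{(k+1)}$. By the chain rule, $\gamma'(\gamma_v(0))$ is real for every $k$-word $v$. So, by Lemma 3.1, $\gamma'\circ\kappa$ is real on $\Lambda_k$.

Suppose that $\gamma'$ is not constant. Then $p$ has a small Jordan neighbourhood on whose boundary $\gamma'\circ\kappa$ is real at only finitely many points. Consider the continua $\beta_k^n(\beta_{k+1}(S_{(k)}))$. Their finite parts lie in $\Lambda_k$ and are pairwise disjoint. They contain $\infty$, and also points which tend to $p$. So infinitely many of them meet this boundary, which is a contradiction.

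Hence $\gamma$ is affine. It follows that there are constants $c$ and $c'$ such that
$$\kappa(z+2\pi i)=c\,\kappa(z)+c'$$
on $\beta_k(\Omega)$, and therefore on $\{\operatorname{Re}z>L\}$. By Koebe's distortion theorem, $\kappa'(z+t)/\kappa'(z)\to1$ as $\operatorname{Re}z\to\infty$, uniformly for $|t|\le2\pi$. So $c=1$ and $\kappa'(z)\to c'/2\pi i$. Here $c'\ne0$, since $\kappa$ is injective.

Now let $\operatorname{Re}z\to\infty$ in the identity $\kappa'(\beta_k(z))\beta'(z)=\mu\kappa'(z)$. Since $\beta'(z)\to0$, we obtain $\mu c'=0$, which is impossible. ∎

For each $k\ge k_0$ we fix a $k$-word $v_k$ with non-real multiplier $\mu_k$. We write $\psi_k=\beta_{v_k}$, let $p_k$ and $\kappa_k$ be its fixed point and Koenigs function, and set $X_k=\kappa_k(\Lambda_k)$.

**Lemma 3.3.** *The pair $(X_k,\mu_k)$ is a spiral set.*

*Proof.* We drop the subscript from $\psi_k$, $p_k$, $\kappa_k$ and $\mu_k$, and write $S=S_{v_k}$. Property (S1) is clear. For (S3) take $\gamma=\kappa\circ\beta_j\circ\kappa^{-1}$, where $j\ge k$ is not the first letter of $v_k$.

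For (S2), take $L_1>\max\{L,\operatorname{Re}p\}$, and let $\mathcal L$ be a branch of $\log\kappa$ on $\{\operatorname{Re}z\ge L_1\}$. Take $L_2>L_1$ such that $\operatorname{Re}\psi(z)>L_1$ for $\operatorname{Re}z>L_2$. On the half-plane $\{\operatorname{Re}z>L_2\}$ we have
$$\mathcal L=\mathcal L\circ\psi+c,$$
where $c$ is a constant with $e^{-c}=\mu$. In particular, $\operatorname{Re}c>0$ and $\operatorname{Im}c\ne0$.

Let $z\in S$ be finite, with $\operatorname{Re}z>L_2$, and let $n$ be least such that $\operatorname{Re}\psi^n(z)\le L_2$. Then $\psi^n(z)$ lies in $S\cap\{L_1\le\operatorname{Re}z\le L_2\}$, which is compact by (3.1). Hence $\mathcal L(z)=nc+O(1)$. As $z\to\infty$ in $S$, we have $\operatorname{Re}z\to\infty$ and $n\to\infty$. Therefore $|\kappa(z)|\to\infty$ and $|\operatorname{Im}\mathcal L(z)|\to\infty$.

Given $r$, choose $r_1$ such that $\operatorname{Re}z>L_2$ and $|\kappa(z)|>r$ at all finite points of $S\setminus B(p,r_1)$. Choose $r_2>r_1$ such that the values of $\operatorname{Im}\mathcal L$ on $S\cap\partial B(p,r_2)$ differ by more than $2\pi$ from those on $S\cap\partial B(p,r_1)$.

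By the boundary bumping theorem, $S\cap\overline{B(p,r_2)}$ contains a continuum $K_0$ which joins $p$ to the outer circle. By the same theorem, $K_0\setminus B(p,r_1)$ contains a continuum $K_0'$ which joins the two circles. Then $K=\kappa(K_0)$ and $K'=\kappa(K_0')$ satisfy (S2). ∎

## 4. Proofs of Theorems 1, 2 and 3

Throughout this section $f$ has a logarithmic tract and $g\in\mathcal B$. We keep the notation of Section 3, and take $R$ and $Z$ from Theorem 4. We first use an argument of Baire type to pass from the escaping set to the closed set $Z$.

**Lemma 4.1.** *Suppose that $D\subset\Omega$ is a domain which meets $\Lambda_{k_0}$. Suppose that $\xi$ is holomorphic and non-constant on $D$, and that $\xi(z)\in I(g)$ whenever $e^z\in I(f)$. Then there are $k\ge k_0$, $N\ge0$ and a non-empty word $u$ such that $\beta_u(p_k)\in D$ and the germ*
$$g^N\circ\xi\circ\beta_u\circ\kappa_k^{-1}$$
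*is admissible for $(X_k,\mu_k)$.*

*Proof.* We claim that there are $k$, $N$, a word $u'$ and an open set $D'\subset D$ such that
$$D'\cap\beta_{u'}(\Lambda_k)\ne\emptyset\quad\text{and}\quad g^N\bigl(\xi(D'\cap\beta_{u'}(\Lambda_k))\bigr)\subset Z.\tag{4.1}$$

Suppose not. Let $D_0=D$, and let $u_0$ be the empty word. Assume that $D_i$ meets $\beta_{u_i}(\Lambda_{k_0+i})$. Since (4.1) fails, there are a point $z$ in this intersection and $n_i\ge i$ such that $|g^{n_i}(\xi(z))|<e^R$. Choose a disc $D_{i+1}$ about $z$ such that
$$\overline{D_{i+1}}\subset D_i\cap\beta_{u_i}(\Omega)\quad\text{and}\quad|g^{n_i}\circ\xi|<e^R\text{ on }\overline{D_{i+1}}.$$
Apply Lemma 3.1 with $z^*\in\Lambda_{k_0+i+1}$. This gives a non-empty $(k_0+i)$-word $v$ such that, with $u_{i+1}=u_iv$, the disc $D_{i+1}$ meets $\beta_{u_{i+1}}(\Lambda_{k_0+i+1})$. This completes the inductive step.

Any point $z\in\bigcap_{i\ge1}\overline{D_i}$ has an address with $|j_n|\to\infty$. So $e^z\in I(f)$, by (3.4). But $\xi(z)\notin I(g)$. This contradiction proves the claim.

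By Lemma 3.1, there is a non-empty $k$-word $v$ such that $\beta_{u'v}(p_k)\in D'$. Let $j\ge k$ differ from the first letter of $v_k$. The points $\beta_{u'v}(\psi_k^n(\beta_j(p_k)))$ are distinct, and tend to $\beta_{u'v}(p_k)$. So one of them lies in $D'$ and is not a critical point of $g^N\circ\xi$. Let $u$ be the corresponding word. Then $\beta_u$ maps the points of $\Lambda_k$ near $p_k$ into $D'\cap\beta_{u'}(\Lambda_k)$, and the result follows from (4.1). ∎

*Proof of Theorem 2.* Apply Lemma 4.1 with $D=\Omega$ and $\xi=h\circ\exp$. Write $\psi$, $p$ and $\kappa$ for $\psi_k$, $p_k$ and $\kappa_k$. By Theorem 4(a), after increasing $N$, the function
$$\eta=g^N\circ h\circ\exp\circ\,\beta_u$$
satisfies $\eta=g^{b_0}\circ\eta\circ\psi^{a_0}$ near $p$, for some $a_0,b_0\ge1$. This identity then holds on all of $\Omega$. The germ $\eta\circ\kappa^{-1}$ is still admissible.

Let $z\in\Lambda_k$. Near $z$ we have $\eta=g^{nb_0}\circ\eta\circ\psi^{na_0}$, and for large $n$ the point $\psi^{na_0}(z)\in\Lambda_k$ is close to $p$. Since $g(Z)\subset Z$ and $Z$ contains no critical point, it follows that $\eta(z)\in Z$ and $\eta'(z)\ne0$. Hence
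$$\eta\circ\beta_v\circ\kappa^{-1}\text{ is admissible for every }k\text{-word }v.\tag{4.2}$$

The word $u$ need not be a $k$-word, so we must remove the restriction on the letters. We claim that, for *every* word $v$, the germ $\eta\circ\beta_v\circ\kappa^{-1}$ is equivalent to an admissible germ. We use induction on the number of letters $j$ of $v$ with $|j|<k$. If there are none, then (4.2) applies.

Otherwise write $v=v'jv''$, where $|j|<k$, and put $\eta_1=\eta\circ\beta_{v'}$. By the inductive hypothesis, the claim holds for $v'j'v''$ whenever $j'\ge k$. By Theorem 4(b), two of these words give equivalent germs. So there are $j'\ge k$, $s\ge1$ and $m,m'\ge0$ such that
$$g^m\circ\eta_1\circ\beta_{j'}=g^{m'}\circ\eta_1\circ\beta_{j'+s}$$
on an open subset of $\Omega$, and hence on $\Omega$. Since $\beta_{j'}(\Omega)$ meets $\{\operatorname{Re}z>L\}$, we deduce that
$$g^m(\eta_1(z))=g^{m'}(\eta_1(z+2\pi is)),\quad\text{for }\operatorname{Re}z>L.$$
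Repeated application gives $g^{nm}(\eta_1(z))=g^{nm'}(\eta_1(z+2\pi ins))$ on this half-plane. Choose $n$ with $j+ns\ge k$. Since $\beta_j(\Omega)$ also meets the half-plane, we have
$$g^{nm}\circ\eta_1\circ\beta_j=g^{nm'}\circ\eta_1\circ\beta_{j+ns}\quad\text{on }\Omega.$$
So $v$ and $v'(j+ns)v''$ give equivalent germs, and the claim follows.

We apply the claim to the words $u,uu,uuu,\dots$, and use Theorem 4(b) once more. This gives $n<n'$ and $m,m'\ge0$ such that
$$g^m\circ h\circ\exp\circ\,\beta_u^{n}=g^{m'}\circ h\circ\exp\circ\,\beta_u^{n'}$$
near $p$. Put $a=(n'-n)|u|$. By (3.3) and the identity theorem,
$$g^m\circ h\circ f^a=g^{m'}\circ h\quad\text{on }\mathbb C.$$

It remains to show that $m'>m$. Suppose not, and put $H_1=g^{m'}\circ h$, so that $g^{m-m'}\circ H_1\circ f^a=H_1$. The exponential $z_1$ of the fixed point of $\beta_u$ is a repelling fixed point of $f^a$. Comparing leading Taylor coefficients at $z_1$, we see that $H_1(z_1)$ is a fixed point of $g^{m-m'}$ whose multiplier has modulus less than one. This is absurd if $m=m'$. It is also impossible if $m>m'$, because $z_1\in\partial I(f)$, and so $H_1(z_1)\in\overline{I(g)}$. Thus the theorem holds with $b=m'-m$. ∎

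*Proof of Theorem 1.* Theorem 2, with $h$ the identity, shows that (a) implies (c). Suppose that (c) holds. By induction,
$$g^m\circ f^{an}=g^{m+bn},\quad\text{for }n\ge0.\tag{4.3}$$
If $z\in I(g)$, then $f^{an}(z)\to\infty$, and so $z\in I(f)$. Thus (c) implies that $I(g)\subset I(f)$.

It follows that (a) implies (b). The same implication, with $f$ and $g$ exchanged, then shows that (c) implies (b). Clearly (b) implies (a), and also that $J(f)=J(g)$.

To show that $A(f)=A(g)$, it suffices by symmetry to prove that $A(g)\subset A(f)$. We use two facts from [16, Section 2]. First, the fast escaping set is unchanged when a function is replaced by an iterate. Second, for large $r$ and all $n$, the union of $f^n(B(0,r))$ with its bounded complementary components contains $B(0,M^n(r/2,f))$.

Increase $m$ to a multiple of $b$. By the first fact, we may then assume that $a=b=1$ in (4.3). By the second fact and the maximum principle, for large $r$,
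$$M^n(r/2,f)\le M(M^n(r/2,f),g^m)\le M(r,g^{m+n})\le M^{m+n}(r,g).$$
Suppose that $|g^{n+\ell}(z)|\ge M^n(r,g)$ for all $n$. By (4.3),
$$M^m(|f^{n+\ell}(z)|,g)\ge|g^{m+n+\ell}(z)|\ge M^{m+n}(r,g).$$
Hence $|f^{n+\ell}(z)|\ge M^n(r,g)\ge M^{n-m}(r/2,f)$ for $n\ge m$, and so $z\in A(f)$. ∎

*Proof of Theorem 3.* The set $\exp(\Lambda_{k_0})$ is uncountable, and by Montel's theorem $\bigcup_nf^n(U)$ omits at most one point. So there are $n\ge0$, a disc $D\subset\Omega$ which meets $\Lambda_{k_0}$, and a branch $\nu$ of $f^{-n}$ which maps $\exp(D)$ into $U$.

Given $\sigma\in\Sigma$, apply Lemma 4.1 to $\xi=\sigma\circ\nu\circ\exp$. Put $z_0=\nu(\exp\beta_u(p_k))$ and $l=n+|u|$. Then $f^l$ is univalent near $z_0$, and $f^l(z_0)=e^{p_k}$ is a repelling fixed point of $f^{|v_k|}$. If $f^{-l}$ denotes the branch which takes $e^{p_k}$ to $z_0$, then the germ
$$\phi=\sigma\circ f^{-l}\circ\exp\circ\,\kappa_k^{-1}$$
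is such that $g^N\circ\phi$ is admissible. Part (a) now follows from Theorem 4(a) and (3.3).

The map $\sigma$ is determined by $k$, $l$, $z_0$ and $\phi$. There are countably many choices for the first three. By Theorem 4(b), for each $k$ the germ $\phi$ lies in one of finitely many equivalence classes. Each of these classes is countable, since an equation $g^m\circ\phi=\phi_0$, with $\phi_0$ non-constant, has at most countably many solutions. This proves (b). ∎

## 5. Examples

**Example 1.** Let $g(z)=e^z$ and $f(z)=e^z+2\pi i$. Then $g\circ f=g^2$, and so $I(f)=I(g)$. Every iterate of $f$ omits $2\pi i$, and every iterate of $g$ omits $0$. By Picard's theorem there is no common iterate, so we cannot take $m=0$ in Theorem 1.

The positive real axis lies in $A'(g)$, as observed in [18]. We show that $A'(f)$ is empty. Suppose that $z=x+iy$ satisfies $|f(z)|=M(|z|,f)$. Then $e^x+2\pi\ge e^{|z|}$, so $y\to0$ as $|z|\to\infty$ through such points. Also
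$$|f(z)|^2=e^{2x}+4\pi e^x\sin y+4\pi^2,$$
and comparison with $\bar z$ shows that $\sin y\ge0$. Hence $\operatorname{Im}f(z)\ge2\pi$. So no orbit which tends to infinity can consist of such points from some time on.

**Example 2.** Let $g(z)=\lambda e^z$, where $\lambda\ne0$. We claim that $f\in\mathcal B$ has the same escaping set as $g$ if and only if
$$f^a=g^b+2\pi ij,\quad\text{for some }a,b\ge1\text{ and }j\in\mathbb Z.$$
This equation gives $g\circ f^a=g^{1+b}$, and so it is sufficient.

Conversely, suppose that $g^m\circ f^a=g^{m+b}$, with $m\ge2$. Then $g^{m-1}\circ f^a-g^{m-1+b}$ is constant. Both terms omit $0$, so the constant is zero, by Picard's theorem. We may therefore reduce to $m\le1$, and the claim follows.

If $f(z)=\lambda'e^z$, then the same use of Picard's theorem gives $j=0$, and then $\lambda'=\lambda$. So of two distinct maps in the exponential family, neither has an escaping set contained in that of the other.

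**Example 3.** Let $f(z)=e^z/4$, and let $g(z)=z+1+e^{-z}$ be Fatou's function, which is not in $\mathcal B$. The half-plane $\{\operatorname{Re}z<1\}$ is mapped by $f$ into a bounded subset of itself. On the other hand, $I(g)$ contains $\{\operatorname{Re}z>0\}$; see [4, Section 2.2]. So $I(f)$ is a proper subset of $I(g)$.

There is no relation $g^m\circ f^a=g^{m+b}$, since by (4.3) this would imply that $I(g)\subset I(f)$. Hence Theorem 2 fails for this pair, with $h$ the identity. Theorem 3(b) also fails, since every non-constant holomorphic map of $U$ into the right half-plane belongs to $\Sigma$.
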